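# Orbital $L$-functions and the Fourier transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a split, simply connected, almost simple group over a finite field of characteristic greater than twice the Coxeter number. Each elliptic term of the stable trace formula for $\mathfrak g$ contains the value at $s=1$ of the Artin $L$-function of a maximal torus. We prove that the trace formula persists for every $s$. Over a local function field, we construct a space of functions on the adjoint quotient which depends on $s$ and specializes to stable orbital integrals at $s=1$. The Fourier transform and the Weil representation deform with it. Over every global function field, the deformed functions satisfy a simple trace formula. For $\mathfrak{gl}(n)$ such a formula comes from the method of Jacquet and Zagier. Our proof uses no Eisenstein series and covers all types, including $E_8$.

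## Introduction

Let $F$ be a local field containing $k=\mathbb F_q$, and let $G$ be a split, simply connected, almost simple group over $k$. Write $r$ for its rank, $N$ for its number of positive roots and $h$ for its Coxeter number. We assume $p>2h$. Let $\chi:\mathfrak g\to\mathfrak c$ be the adjoint quotient. The stable orbital integrals of $f\in C_c^\infty(\mathfrak g(F))$ form a function $\rho_f$ on $\mathfrak c^{rs}(F)$.

Endoscopy for Lie algebras rests on two facts. The first is local: $\rho_{\hat f}$ depends only on $\rho_f$ (see [W1] and [KP] in characteristic $0$). So stable orbital integrals have a Fourier transform of their own. The space $FC^{st}(\mathfrak g(F))$, which Waldspurger determines in [W2], is an instance of an uncertainty principle for this transform. The second fact is global. Over a global field $\mathbf F$, under suitable support conditions, one has the stable trace formula
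$$(1)\qquad \sum_{a\in\mathfrak c^{rs}(\mathbf F)}\ \prod_w\rho_{f_w}(a)=\sum_{a\in\mathfrak c^{rs}(\mathbf F)}\ \prod_w\rho_{\hat f_w}(a).$$
At almost every place $\rho_{f_w}(a)=L_w(1,\sigma_a)$, where $\sigma_a$ is the Galois representation on the cocharacters of the torus attached to $a$. We ask whether these two facts are special to the point $s=1$.

In type $A$ they are not. In rank one, the quadratic $L$-functions are the Fourier coefficients of an Eisenstein series of half-integral weight [Co]. For $GL(n)$, Jacquet and Zagier [JZ] integrate the kernel of the trace formula against a mirabolic Eisenstein series; see [Ya] for general $n$ and [Ch] for the Lie algebra. The corresponding refinements of orbital integrals are zeta functions of orders [Y1]. This method needs a flag variety on which maximal tori have an open orbit, and that happens only in type $A$. For general groups, Frenkel, Langlands and Ngô [FLN] use $L(s,\sigma_a)$ as a regularization and let $s$ tend to $1$. They aim at Poisson summation for the linear structure of the adjoint quotient, which is a different formula from (1).

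We answer the question in every type. To a $G(\mathfrak o_F)$-equivariant $\ell$-adic complex $\mathcal F$ on $\mathfrak g(F)$, with trace function $f$, we attach a function $\rho^s_{\mathcal F}$ on $\mathfrak c^{rs}(F)$, its *orbital $L$-function*. Its values are rational in $q^{-s}$, and $\rho^1_{\mathcal F}=\rho_f$. For the constant sheaf $\mathbf 1$ on $\mathfrak g(\mathfrak o_F)$, one has $\rho^s_{\mathbf 1}(a)=L(s,\sigma_a)$ when $a$ is integral and its discriminant has valuation at most $1$. These functions span a space $\mathcal S(F)$ which contains $C_c^\infty(\mathfrak c^{rs}(F))$. Our main results are the following.

(2) *The function $\rho^s_{\hat{\mathcal F}}$ depends only on the function $\rho^s_{\mathcal F}$, and does so linearly. The resulting automorphism $\mathfrak F_s$ of $\mathcal S(F)$ is part of a Weil representation, in which the dilation by $\lambda$ carries the factor $|\lambda|^{r/2+N(1-s)}$.*

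(3) *Let $\mathbf F$ be any function field over $k$ and let $f\in\bigotimes'_w\mathcal S(F_w)$. If $f$ has Eisenstein support at one place and $\mathfrak F_sf$ has Eisenstein support at another, then*
$$\sum_{a\in\mathfrak c^{rs}(\mathbf F)}f(a)=\sum_{a\in\mathfrak c^{rs}(\mathbf F)}(\mathfrak F_sf)(a).$$

Eisenstein elements are the analogues of Eisenstein polynomials, see 1.6. The exponent in (2) is that of the real Dunkl transform [Du] with multiplicity $1-s$. So $\mathfrak F_s$ may be viewed as a non-archimedean Dunkl transform for an arbitrary Weyl group. We also obtain an exact reciprocity formula for sums of $L$-functions of Weyl group covers, valid in the critical strip. Finally, $FC^{st}$ deforms, and so does the compatibility of the Fourier transform with non-standard endoscopy.

The proof has three steps.

First, the variable $s$ records the weights of perverse sheaves. For the Hitchin fibration this is the perverse filtration, whose relation to zeta functions in type $A$ is due to Maulik–Yun [MY] and Migliorini–Shende [MS]. Yun [Y2] uses Hitchin fibers to construct a perverse filtration for affine Springer fibers of general groups. We prove an Euler product for the graded trace, with general coefficient sheaves. We do so on the stack of abstract cameral covers of Donagi and Gaitsgory [DG], where the singular points deform independently.

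Second, we multiply a test sheaf by a rapidly oscillating Gaussian and apply Poisson summation. This writes a Hitchin complex as the direct image of a much larger one under a linear map.

Third, that direct image can only raise perverse degrees, while both complexes are symmetric about degree $0$. So it preserves each degree, and the identity holds for every $s$. The passage from global to local then follows the pattern of [W1].

Section 1 contains preliminaries. Section 2 defines the local factors and Section 3 states the results precisely. The Euler product is proved in Section 4 and the reciprocity law in Section 5. Section 6 completes the proofs.

Our results are limited to equal characteristic, whereas [W2] treats $p$-adic fields. We prove no Plancherel formula for $\mathfrak F_s$, and we do not determine the boundary terms that (3) would acquire for general test functions.

## 1. Preliminaries

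### 1.1 Notations

Fix a non-trivial character $\psi$ of $k$, a prime $\ell\ne p$ and an isomorphism $\bar{\mathbb Q}_\ell\simeq\mathbb C$. Let $T$ be a split maximal torus, $W$ the Weyl group and $V=X_*(T)\otimes\bar{\mathbb Q}_\ell$.

Choose homogeneous coordinates $\chi_1,\dots,\chi_r$ on $\mathfrak c=\mathfrak t/W$, of degrees $2=d_1\le\dots\le d_r=h$. The quadratic form $Q=\chi_1$ is non-degenerate, and we put $\langle X,X\rangle=2Q(X)$. Homotheties of $\mathfrak g$ induce an action $(\lambda,a)\mapsto\lambda\cdot a$ on $\mathfrak c$. We write $\mathrm{disc}$ for the discriminant. For a point $a$ of $\mathfrak c$ with values in a ring, $\mathfrak g_a$ and $\mathfrak t_a$ are the fibers above $a$.

A *cameral cover* $\pi:\tilde Y\to Y$ is a $W$-scheme which is étale locally of the form $\mathfrak t_a$. It defines a sheaf $\sigma=(\pi_*\bar{\mathbb Q}_\ell\otimes V)^W$. If $Y=U\times B$ with $U$ a smooth curve, $\sigma^{(m)}$ denotes the symmetric power of $\sigma$ on $U^{(m)}\times B$.

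### 1.2 Weights

All complexes are bounded, constructible and mixed. We write $t_K$ for the trace function of $K$ over $k$. The trace functions over all finite extensions $k'$ determine the class of $K$ in the Grothendieck group [La, 1.1.2].

Put $\langle1\rangle=[1](1/2)$, normalized so that $t_{K\langle1\rangle}=q^{-1/2}t_K$. Let $\mathbf L$ be the class of $\bar{\mathbb Q}_\ell(-1)$. We denote by $K_0(X)$ the Grothendieck group of $X$ with the elements $1-\mathbf L^{-m}$, $m\geq1$, inverted.

Put $z=q^{s-1}$. For a simple perverse sheaf $P$ of weight $j$, define
$$t^s_P=z^jt_P.$$
Extend this to $K_0(X)$ by linearity, with $\mathbf L$ acting by $qz^2$. The values lie in $\mathbb C(z)$, their poles satisfy $|qz^2|=1$, and $t^1=t$. Standard properties of pure perverse sheaves [BBD] give:

(1) $t^s$ commutes with finite direct images, with external products, and with twisting by a lisse sheaf of rank one and weight $0$;

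(2) smooth pullback of relative dimension $e$ multiplies $t^s$ by $z^e$, and $\langle1\rangle$ multiplies it by $q^{-1/2}z^{-1}$.

### 1.3 Balanced complexes

We call $K$ *balanced* if it is pure of weight $0$ and if ${}^pH^jK$ and ${}^pH^{-j}K$ are isomorphic over $\bar k$ for all $j$.

**Lemma.** *(i) Let $\mathsf h:M\to X$ be a proper morphism from a Deligne–Mumford stack to a scheme. If $P$ is perverse and pure of weight $0$ on $M$, then $\mathsf h_*P$ is balanced.*

*(ii) Let $\Phi$ be either $\pi_!$ for an affine morphism $\pi$, or $i^*\langle\dim X'-\dim X\rangle$ for a morphism $i:X'\to X$ of smooth equidimensional schemes. Let $\Phi$ also denote the corresponding operation on functions. If $K$ and $\Phi K$ are balanced, then $t^s_{\Phi K}=\Phi(t^s_K)$.*

Proof. (i) The complex $K=\mathsf h_*P$ is pure by Deligne's theorem. Put $P_j={}^pH^jK$. By a theorem of Gabber, the Verdier dual of a perverse sheaf pure of weight $0$ has the complex conjugate trace functions [Ka, 1.8.1]. Applying this to $P$ and to each $P_j$ gives
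$$\sum_j(-1)^j[\mathbb DP_j]=[\mathbb DK]=\sum_j(-1)^j[(\mathbb DP_j)(-j)].$$
The parts of weight $j$ give $[\mathbb DP_{-j}]=[(\mathbb DP_j)(-j)]$. Both sheaves are geometrically semisimple, which proves (i).

(ii) By Artin's theorem, $\Phi$ sends perverse sheaves to perverse degrees $\ge0$ [BBD, 4.1]. In the second case, factor $i$ through its graph. Put
$$m_j(y)=\sum_{e\ge0}\mathrm{length}\big({}^pH^e\Phi P_j\big)\,y^e,$$
with lengths taken over $\bar k$. Over $\bar k$ we have $K=\bigoplus P_j[-j]$. Since $\Phi K$ is balanced, $\sum_jy^jm_j(y)$ is invariant under $y\mapsto y^{-1}$. Its derivative at $1$ therefore vanishes. Since $m_j=m_{-j}$, this derivative is $\sum_jm_j'(1)$. The coefficients of the $m_j$ are non-negative, so every $m_j$ is constant.

Thus $\Phi P_j$ is perverse. It then equals ${}^pH^j\Phi K$, which is pure of weight $j$. $\square$

For pullbacks, (ii) plays the role of the independence of the family proved in [MY].

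### 1.4 Covariants

The gradients $\nabla\chi_i$ form a basis over $k[\mathfrak c]$ of the $W$-equivariant maps $\mathfrak t\to\mathfrak t$. Hence they also form a basis of the $G$-equivariant maps $\mathfrak g\to\mathfrak g$.

Let $R$ be a $k$-algebra and $a\in\mathfrak c(R)$. A *covariant* $\theta=\sum p_i\nabla\chi_i$, with $p_i\in R$, maps $\mathfrak t_a$ to some $\mathfrak t_{a'}$ and $\mathfrak g_a$ to $\mathfrak g_{a'}$. If the first map is an isomorphism, its inverse is again a covariant. The second map is then an isomorphism too.

**Lemma.** *Let $(R,I)$ be a henselian pair, and suppose $a'\equiv a$ modulo $\mathrm{disc}(a)^2I$. There is a covariant congruent to the identity modulo $I$ which gives isomorphisms $\mathfrak t_a\simeq\mathfrak t_{a'}$ and $\mathfrak g_a\simeq\mathfrak g_{a'}$.*

Proof. The covariant $\mathrm{id}+\sum p_i\nabla\chi_i$ sends $a$ to $a+\Gamma p+O(p^2)$, where $\Gamma$ is the Gram matrix of the gradients. Its determinant $e$ is a non-zero constant times $\mathrm{disc}(a)$. Take $p=e\,\mathrm{adj}(\Gamma)y$. The image becomes $a+e^2(y+O(y^2))$, and Hensel's lemma gives a solution $y\in I^r$. The resulting map $\mathfrak t_a\to\mathfrak t_{a'}$ of finite flat schemes is an isomorphism modulo $I$, hence an isomorphism. $\square$

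### 1.5 Stable orbital integrals

Let $F$ have ring of integers $\mathfrak o$, uniformizer $\varpi$ and residue field $k_F$ of order $q_F$. Give volume $1$ to $\mathfrak g(\mathfrak o)$ and $\mathfrak c(\mathfrak o)$, and let $\omega_a$ be the quotient measure on $\mathfrak g_a(F)$. For $a\in\mathfrak c^{rs}(F)$, put
$$\rho_f(a)=\nu^{-1}\int_{\mathfrak g_a(F)}f\,\omega_a,\qquad \nu=|G(k_F)|\,q_F^{-\dim G}=\prod_i(1-q_F^{-d_i}).$$
We use the same notation for finite products of local fields. By Weyl's integration formula, $|\mathrm{disc}(a)|^{-1/2}\omega_a$ is the canonical invariant measure on each orbit. Hence:

(1) an invertible covariant carries $|\mathrm{disc}(a)|^{-1/2}\omega_a$ to $|\mathrm{disc}(a')|^{-1/2}\omega_{a'}$.

The function $\mathrm{disc}\circ\chi$ has zero differential at non-regular elements. So if $a\in\mathfrak c(\mathfrak o)$ and $\mathrm{val}\,\mathrm{disc}(a)\le1$, every point of $\mathfrak g_a(\mathfrak o)$ has regular reduction. Counting the points of the regular orbit gives:

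(2) for such $a$, $\rho_{1_{\mathfrak g(\mathfrak o)}}(a)=L(1,\sigma_a)$.

Now let $\mathbf F$ be the function field of a smooth, projective, geometrically connected curve $C$ of genus $g$. Let $a\in\mathfrak c^{rs}(\mathbf F)$ and $f=\otimes f_w$. Suppose that, at some place $v$, the torus of $a$ is anisotropic and the orbital integrals of $f_v$ are constant on the stable class $a$. Give volume $1$ to $\prod G(\mathfrak o_w)$. Then
$$(3)\qquad\int_{G(\mathbf F)\backslash G(\mathbb A)}\sum_{X\in\mathfrak g_a(\mathbf F)}f(x^{-1}Xx)\,dx=q^{r(g-1)}L(1,\sigma_a)\prod_w\frac{\rho_{f_w}(a)}{L_w(1,\sigma_a)}.$$
This is the pre-stabilization of an elliptic term ([Ko]; see [N1] for function fields), written with Tamagawa measures. The $\kappa$-orbital integrals with $\kappa\neq1$ vanish at $v$.

### 1.6 Eisenstein elements

Put
$$\mathfrak E=\{a\in\mathfrak c(\mathfrak o):\ a_i\equiv0\bmod\varpi\text{ for all }i,\quad a_r\equiv\varpi\bmod\varpi^2\}.$$
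An element is *Eisenstein* if it lies in $\lambda\cdot\mathfrak E$ for some $\lambda\in F^\times$ and some choice of $\varpi$. Such elements form an open subset $\mathfrak c^{Eis}(F)$ of $\mathfrak c^{rs}(F)$.

For $a\in\mathfrak E$, the element $\varpi^{-1/h}\cdot a$ reduces to the regular point $(0,\dots,0,1)$. So the cameral cover becomes unramified over $F(\varpi^{1/h})$, and inertia acts through a Coxeter element. The same holds in a family of such elements. Therefore:

(1) étale locally near $\varpi=0$, the sheaf $\sigma$ of such a family is a constant family of sums of non-trivial Kummer sheaves, extended by zero.

Let us show:

(2) if $\chi(X)\in\mathfrak E$, there is exactly one coset $xG(\mathfrak o)$ with $x^{-1}Xx\in\mathfrak g(\mathfrak o)$, and the reduction of $x^{-1}Xx$ is regular nilpotent.

By Lang's theorem we may work over the completed maximal unramified extension. There, existence follows from the Kostant section. Suppose that $X$ is integral. Its reduction is nilpotent. So $X$ lies in the Moy–Prasad lattice $\mathfrak g_{y,1/h}$, where $y$ is the barycenter of an alcove at the standard vertex. Modulo $\varpi^2$, $\chi_r(X)$ is a monomial in the $r+1$ components of $X$ along the simple affine roots, and it involves all of them. Hence these components are all non-zero, and the reduction is regular.

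For uniqueness we argue as in [W2, 8.10]. The set of points $y'$ with $X\in\mathfrak g_{y',1/h}$ is convex. Inside the alcove, every simple affine root is at least $1/h$ at such a point, which forces $y'=y$. So $X$ determines the alcove, and hence its vertex of standard type. This proves (2).

In particular, the orbital integrals of $1_{\mathfrak g(\mathfrak o)}$ are constant on each stable class in $\mathfrak E$.

### 1.7 Test complexes

Let $L'\subset L$ be two lattices of the form $\varpi^n\mathfrak g(\mathfrak o)$, and regard $L/L'$ as an affine space over $k$. A *test complex* is a complex on the quotient stack of some $L/L'$ by $G(\mathfrak o/\varpi^n)$, with $n$ large. We identify test complexes under pullback and extension by zero. The trace functions of test complexes span the $G(\mathfrak o)$-invariant elements of $C_c^\infty(\mathfrak g(F))$.

We call $\mathcal F$ *integral* if one can take $L=\mathfrak g(\mathfrak o)$. We call it *unitary* if $\mathcal F\langle\dim\mathfrak g(\mathfrak o)/L'\rangle$ is perverse and pure of weight $0$ on $L/L'$; the dimension here may be negative. The constant sheaf $\mathbf 1$ on $\mathfrak g(\mathfrak o)$ is unitary. By 1.6(2), the closed subset $\chi^{-1}(\mathfrak E)$ of $\mathfrak g(\mathfrak o/\varpi^2)$ is smooth. A shift $\langle e\rangle$ of its constant sheaf is a unitary complex, which we denote by $\mathcal E$.

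Fix a non-zero differential $\eta$ and put $\psi_F(x)=\psi(\mathrm{tr}\,\mathrm{Res}\,x\eta)$. Consider the operators
$$\mathbf n(x)f(X)=\psi_F(xQ(X))f(X),\qquad \mathbf m(\lambda)f(X)=|\lambda|^{\dim\mathfrak g/2}f(\lambda X),$$
and the Fourier transform $\mathfrak F$ for the self-dual measure. They generate the Weil representation of a central extension of $SL_2(F)$ [We]. They lift to test complexes, with powers of $q^{-1/2}$ replaced by powers of $\langle1\rangle$. The lifts preserve unitarity, and $\mathfrak F^2=\mathbf m(-1)$ [La].

**Lemma.** *If $|c|$ is small enough, $\mathbf n(c)\mathcal F\simeq\mathcal F$. If $c^{-1}L'^\perp\subset L'$, then*
$$\mathfrak F\,\mathbf n(c)\mathcal F\simeq\gamma(c)\otimes\mathbf n(-1/c)\,\mathbf m(-1/c)\mathcal F.$$
*Here $\gamma(c)$ has rank one and weight $0$, and its trace is the Weil index of $cQ$. Both statements hold for families of test complexes over a base.*

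Proof. The first statement is clear. For the second, complete the square. It remains to see that the direct image of the Artin–Schreier sheaf $\psi_F(cQ)$ to $\mathfrak g(F)/L'$ is concentrated at $0$ and has rank one there. Outside $L'$, this sheaf is a non-trivial character along each coset of $c^{-1}L'^\perp$, so the direct image vanishes. At $0$ we obtain the cohomology of a non-degenerate quadratic form on $L'/c^{-1}L'^\perp$. It has rank one, lies in the middle degree and is pure. $\square$

## 2. Definition of the orbital $L$-functions

### 2.1 A local deformation space

Write $F=F_w$ for a closed point $w$ of a smooth curve over $k$. Let $\mathcal F$ be an integral test complex, defined on $\mathfrak g(\mathfrak o/\varpi^n)$ with $n\ge2$. For an effective divisor $\Delta$, put $\Delta^\sharp=3\Delta+nw$.

Let $Z$ be the scheme of pairs $(\Delta,\alpha)$, where $\alpha\in\mathfrak c(\mathcal O_{\Delta^\sharp})$ and $\mathrm{disc}(\alpha)$ generates the ideal of $\Delta$ in $\mathcal O_{\Delta^\sharp}$. A regular element $a\in\mathfrak c(\mathfrak o)$ defines a point $\zeta_a\in Z(k)$, with $\Delta=\mathrm{val}(\mathrm{disc}\,a)\,w$. We work near this point.

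Over an Artin ring, every point of $Z$ comes from a section $\tilde\alpha$ on the formal neighborhood of $\Delta^\sharp$, with $\Delta$ the divisor of $\mathrm{disc}(\tilde\alpha)$. Such sections lift freely. So $Z$ is smooth.

For $(\Delta,\alpha)\in Z(k')$, choose a lift $\tilde\alpha$. Let $f$ be the trace function of $\mathcal F$ over $k'$, multiplied by the unit function at the other points of $\Delta^\sharp$. Put
$$R_{\mathcal F}(\Delta,\alpha)=\rho_f(\tilde\alpha)\prod_{x\in|\Delta^\sharp|}\det(1-q_x^{-1}\mathrm{Fr}_x\mid\sigma_x).$$
Let us show:

(1) $R_{\mathcal F}$ is the trace function of a class in $K_0(Z)$.

By Lemma 1.4 and 1.5(1), $\rho_f(\tilde\alpha)$ does not depend on the lift. So it equals
$$|k'|^{-2N\deg\Delta^\sharp}\ \prod_x\nu_x^{-1}\sum_{X\in\mathfrak g(\mathcal O_{\Delta^\sharp}),\ \chi(X)=\alpha}f(X).$$
The sum is the trace of a direct image. The product of determinants, and each product $\prod_x(1-q_x^{-d_i})$, are expressed by exterior powers of direct images along the finite map $\Delta^\sharp\to Z$. Finally, the characteristic polynomial of a permutation of at most $e$ letters divides $\prod_{j\le e}(1-y^j)^e$, and the quotient is expressed by symmetric powers. So $\prod_x\nu_x$ is invertible in $K_0(Z)$. This proves (1).

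### 2.2 The definition

Lift the universal $\alpha$ to a section of $\mathfrak c$ on $U\times Z$, where $U$ is an affine neighborhood of $w$ and $Z$ has been shrunk to an affine neighborhood of $\zeta_a$. This gives sheaves $\sigma^{(m)}$ on $U^{(m)}\times Z$. For $R\in K_0(Z)$, put
$$\ell_a(R)=z^{-\dim Z}\sum_{m\ge0}(qz^2)^{-m\deg w}\ t^s_{\sigma^{(m\deg w)}\otimes R}(mw,\zeta_a).$$
The perverse constituents of $\sigma^{(m)}\otimes R$ have weight at most $m$ plus a constant. So the series converges in $\mathbb C((z^{-1}))$. We define
$$\rho^s_{\mathcal F}(a)=\ell_a(R_{\mathcal F}),$$
and $\rho^s_{\mathcal F}(a)=0$ if $a\notin\mathfrak c(\mathfrak o)$.

This does not depend on the choices, by 1.2(2). Indeed, two lifts of $\alpha$ give isomorphic covers on an étale neighborhood of $\Delta^\sharp$, by Lemma 1.4. Increasing $n$ replaces $Z$ by a scheme smooth over it. An étale neighborhood of $w$ with the same residue field induces étale maps on $Z$ and on the symmetric powers, at the points in question. Any $k$-isomorphism between completions of two curves agrees, to any prescribed order, with one given by a common étale neighborhood. So $\rho^s_{\mathcal F}$ depends only on $\mathcal F$ and on the $k$-algebra $F$.

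### 2.3 First properties

The function $\rho^s_{\mathcal F}$ is locally constant and additive in the class of $\mathcal F$. For a complex $\gamma$ on $\mathrm{Spec}\,k$, we have $\rho^s_{\gamma\otimes\mathcal F}=t^s_\gamma\,\rho^s_{\mathcal F}$. By 1.2(1):

(1) if $P$ is a linear form in the coordinates of $\mathfrak c$, twisting $\mathcal F$ by the Artin–Schreier sheaf $\psi_F(P\circ\chi)$ multiplies $\rho^s_{\mathcal F}(a)$ by $\psi_F(P(a))$.

We also have:

(2) if $a\in\mathfrak c(\mathfrak o)$ and $\mathrm{val}\,\mathrm{disc}(a)\le1$, then $\rho^s_{\mathbf 1}(a)=L(s,\sigma_a)$.

Indeed, $R_{\mathbf 1}=1$ near $\zeta_a$, by 1.5(2). The cameral curve is smooth over $Z$ near $w$. So $\sigma^{(m)}$ is a direct summand of the direct image of a constant sheaf under a finite map from a smooth scheme. It is therefore a shift of a perverse sheaf pure of weight $m+\dim Z$. Since $(qz)^{-1}=q^{-s}$, we obtain (2).

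## 3. Presentation of the results

### 3.1 The local theorem

Put $\kappa=r/2+N(1-s)$.

**Proposition.** *(i) $\rho^s_{\mathcal F}(a)$ is a rational function of $z$, with no poles outside the lines $\mathrm{Re}(s)=0$ and $\mathrm{Re}(s)=1/2$. At $s=1$ it equals $\rho_f(a)$, where $f=t_{\mathcal F}$.*

*(ii) The definition of $\rho^s_{\mathcal F}$ extends uniquely to all test complexes so that $\rho^s_{\mathbf m(\lambda)\mathcal F}(a)=|\lambda|^\kappa\rho^s_{\mathcal F}(\lambda\cdot a)$.*

Let $\mathcal S(F)$ be the $\mathbb C(z)$-vector space of functions on $\mathfrak c^{rs}(F)$ spanned by the $\rho^s_{\mathcal F}$. Unitary complexes suffice to span it. Its elements have bounded support. By 2.3(1), it is stable under multiplication by locally constant functions on $\mathfrak c(F)$. The function $\rho^s_{\mathbf 1}$ is non-zero at every regular point of $\mathfrak c(\mathfrak o)$, because it is positive there for $s=1$. Hence $\mathcal S(F)$ contains $C_c^\infty(\mathfrak c^{rs}(F))$. On $\mathcal S(F)$ we put
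$$\mathbf n(x)f(a)=\psi_F(xQ(a))f(a),\qquad\mathbf m(\lambda)f(a)=|\lambda|^\kappa f(\lambda\cdot a).$$

**Theorem.** *There is a unique linear automorphism $\mathfrak F_s$ of $\mathcal S(F)$ such that*
$$\mathfrak F_s\,\rho^s_{\mathcal F}=\rho^s_{\mathfrak F\mathcal F}$$
*for every test complex $\mathcal F$. The operators $\mathbf n(x)$, $\mathbf m(\lambda)$ and $\mathfrak F_s$ satisfy every group relation satisfied by $\mathbf n(x)$, $\mathbf m(\lambda)$ and $\mathfrak F$ on $C_c^\infty(\mathfrak g(F))$. If $\psi_F$ has conductor $\mathfrak o$, then $\mathfrak F_s$ fixes $\rho^s_{\mathbf 1}$.*

### 3.2 The global theorem

Let $C$ and $\mathbf F$ be as in 1.5, and define all local characters by one rational differential $\eta$. Let $\mathcal S(\mathbb A)$ be the restricted tensor product of the spaces $\mathcal S(F_w)$ with respect to the functions $\rho^s_{\mathbf 1}$.

For $f=\otimes f_w$ and $a\in\mathfrak c^{rs}(\mathbf F)$, put $f(a)=\prod_wf_w(a)$. By 2.3(2), this is the Artin $L$-function $L(s,\sigma_a)$ times finitely many correction factors. It is a rational function of $z$. Put
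$$\Lambda(f)=\sum_{a\in\mathfrak c^{rs}(\mathbf F)}f(a).$$
The sum is finite. The product formula gives:

(1) $\Lambda$ is invariant under $\mathbf n(x)$ and $\mathbf m(\lambda)$ for $x\in\mathbf F$ and $\lambda\in\mathbf F^\times$.

**Theorem.** *Let $f=\otimes f_w\in\mathcal S(\mathbb A)$, and let $v\ne v'$ be two places. Suppose that $f_v$ has compact support in $\mathfrak c^{Eis}(F_v)$ and that $\mathfrak F_sf_{v'}$ has compact support in $\mathfrak c^{Eis}(F_{v'})$. Then*
$$\Lambda(f)=\Lambda(\mathfrak F_sf).$$

## 4. The Euler product

### 4.1 The stack of cameral covers

For a cameral cover $\pi$, put $\mathcal V=(\pi_*\mathcal O\otimes\mathfrak t)^W$. This is a vector bundle of rank $r$. A *generator* is a local section $\theta$ of $\mathcal V$ which identifies the cover with $\mathfrak t_{\chi(\theta)}$. The sections $\nabla\chi_i(\theta)$ then form a basis of $\mathcal V$.

Fix a finite set $S$ of places, and for each $w\in S$ a scheme $Z_w$ as in 2.1. Let $\mathcal Y$ be the stack which classifies:

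- points $(\Delta_w,\alpha_w)$ of the $Z_w$, with the $\Delta_w^\sharp$ pairwise disjoint;
- a cameral cover of $C$ which is étale outside $\bigcup\Delta_w$;
- a generator on each $\Delta_w^\sharp$, with invariant $\alpha_w$.

Being cameral is an open condition on finite flat $W$-covers [DG]. So $\mathcal Y$ is algebraic and locally of finite type, with affine diagonal. Let us show:

(1) the morphism $\mathcal Y\to\prod Z_w$ is smooth.

Consider a small extension of Artin rings. On the formal neighborhood of $\Delta^\sharp_w$, extend the generator. Then lift its invariant compatibly with the given point of $Z_w$. On the complement the cover is étale, so it lifts uniquely. These lifts agree on the punctured neighborhoods, and they glue by the theorem of Beauville and Laszlo. This proves (1).

Let $a\in\mathfrak c^{rs}(\mathbf F)$. Choose $\lambda_w\in\mathbf F^\times$ for every place $w$, equal to $1$ outside $S$, such that $a_w=\lambda_w\cdot a$ is integral at $w$. Assume that $\mathrm{disc}(a_w)$ is a unit for $w\notin S$, and that $a_v\in\mathfrak E$ for some $v\in S$. Put
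$$D=\sum_w\mathrm{val}_w(\lambda_w)\,w,\qquad A_D=\bigoplus_iH^0(C,\mathcal O(d_iD)).$$
Then $a\in A_D(k)$. On an étale neighborhood $A^\circ$ of $a$ in $A_D$, the discriminant divisor splits into parts $\Delta_w$. This gives a morphism $A^\circ\to\mathcal Y$, where the generator at $w$ is $\lambda_w$ times the tautological section. Fix a smooth, affine, connected chart $B\to\mathcal Y$ and a point $b\in B(k)$ above the image of $a$ [LMB, 6.3].

### 4.2 A product formula in the Grothendieck group

Let $R_w\in K_0(Z_w)$ for $w\in S$, with $R_v$ supported on the closed locus $\alpha_v\in\mathfrak E$. Let $B_0\subset B$ be the inverse image of this locus. Let $R$ be the product of the pullbacks of the $R_w$ to $B$.

Above $B_0$, the sheaf $\sigma$ has no $H^0$ or $H^2$ on the fibers $C$, by 1.6(1). Hence
$$\mathcal L=\sum_m\mathbf L^{-m}\,\mathrm{pr}_*\sigma^{(m)}$$
is a finite sum in $K_0(B_0)$. Its trace is the value at $1$ of the $L$-function of the sheaf $\sigma$.

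**Lemma.** *We have*
$$t^s_{\mathcal LR}(b)=z^{\dim B}\,L^S(s,\sigma_a)\prod_{w\in S}\ell_{a_w}(R_w).$$

Proof. Let us first show:

(1) for every complex $K$ on $B_0$, $t^s$ commutes with $\mathrm{pr}_*$ on $\sigma^{(m)}\otimes K$.

Let $j$ be the inclusion of $(C-v)^{(m)}\times B_0$ in $C^{(m)}\times B_0$. Near a boundary point, separate the part of the divisor lying at $v$ from the rest. By 1.6(1), our complex is then étale locally an external product. The first factor is a symmetric power of a sum of non-trivial Kummer sheaves. Up to shift, it is a semisimple perverse sheaf whose $!$- and $*$-extensions across the boundary agree. Indeed, it is a direct summand of a finite direct image of external products of such Kummer sheaves.

It follows that every simple perverse constituent $P$ of $\sigma^{(m)}\otimes K$ satisfies $P=j_!j^*P=j_*j^*P$. Since $(C-v)^{(m)}$ is affine, Artin's theorem shows that $\mathrm{pr}_*P$ is perverse. It is pure of the same weight as $P$. This proves (1).

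The left side of the lemma is therefore
$$\sum_m(qz^2)^{-m}\sum_{E\in C^{(m)}(k)}t^s_{\sigma^{(m)}\otimes R}(E,b).$$
Write $E=\sum m_ww$. Near $E$, the addition map $\prod_wC^{(m_w\deg w)}\to C^{(m)}$ is étale. For $w\in S$, Lemma 1.4 identifies the cover on an étale neighborhood of $(w,b)$ with the pullback of the cover of 2.2. For $w\notin S$, the cover is étale near $(w,b)$, so it is locally pulled back from the fiber at $b$. These neighborhoods can be chosen with trivial residue extensions.

So $\sigma^{(m)}\otimes R$ is locally the pullback of an external product, under a morphism which is smooth by 4.1(1). By 1.2, the sum factors over the places. The factor at $w\in S$ is $\ell_{a_w}(R_w)$. The factor at $w\notin S$ is $L_w(s,\sigma_a)$, as in 2.3(2). $\square$

### 4.3 Proof of Proposition 3.1(i)

Take $C=\mathbb P^1$ and $v=\infty$, and let $w$ be a finite place with $F_w\simeq F$. Choose a global $a$ which is close to the given element at $w$ and Eisenstein at $v$. Apply Lemma 4.2 with $R_w=R_{\mathcal F}$. At each other place $x\in S$, take for $R_x$ the skyscraper sheaf at $\zeta_{a_x}$.

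On the fiber at $\zeta_{a_x}$, the sheaf $\sigma$ embeds in its middle extension. The cokernel $\tau$ is supported at $x$, and Frobenius has finite order on it. The symmetric powers of the middle extension are shifts of pure perverse sheaves. Hence
$$\ell_{a_x}(R_x)=z^{-\dim Z_x}\,L_x(s,\sigma_a)\,\det\big(1-(qz^2)^{-\deg x}\mathrm{Fr}_x\mid\tau\big).$$
Lemma 4.2 now expresses $\rho^s_{\mathcal F}(a)$ as a rational function. The assertion about poles follows from Weil's theorem on the zeros of $L(s,\sigma_a)$.

At $s=1$ we have $t^1=t$. All Euler factors away from $w$ cancel. What remains is $R_{\mathcal F}(\zeta_a)\det(1-q_w^{-1}\mathrm{Fr}_w\mid\sigma_w)^{-1}$, which is $\rho_f(a)$. $\square$

### 4.4 Higgs structures

Let $M_D$ be the stack of pairs $(E,\phi)$, where $E$ is a $G$-bundle on $C$ and $\phi\in H^0(C,\mathrm{ad}E(D))$. Let $\mathsf h:M_D\to A_D$ be the Hitchin morphism. We use the following theorem ([N2, §6.1]; see also [CL]).

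(1) The generically regular points $a$ for which $\sigma_a$ has no geometric invariants form an open subset $A_D^{ani}$. Above it, $M_D$ is a Deligne–Mumford stack and $\mathsf h$ is proper.

It is stated there for suitable large $D$. The general case follows, because $M_D$ is closed in $M_{D_1}$ for $D_1\ge D$.

A *Higgs structure* on a cameral cover is a $G$-bundle $E$ with a linear map $\mu:\mathcal V\to\mathrm{ad}E$. We require that, for each local generator $\theta$, the element $X=\mu(\theta)$ satisfies
$$\chi(X)=\chi(\theta),\qquad\mu(\nabla\chi_i(\theta))=\nabla\chi_i(X).$$
By 1.4 it suffices to check this for one generator. Let $M_{\mathcal Y}\to\mathcal Y$ be the stack of Higgs structures, and let $\mathsf h:M_B\to B$ be its pullback to $B$. Its pullback to $A^\circ$ is the restriction of $M_D$. The generators at $S$ give a morphism
$$\mathrm{ev}:M_B\to\prod_{w\in S}\big[\mathfrak g(\mathfrak o_w/\varpi_w^{n_w})\big/G(\mathfrak o_w/\varpi_w^{n_w})\big].$$

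**Lemma.** *The morphism $\mathrm{ev}$ is smooth. The morphism $\mathsf h$ is smooth at the points where $X$ is everywhere regular. After shrinking $B$ around $b$, the stack $M_B$ is Deligne–Mumford and $\mathsf h$ is proper.*

Proof. We use infinitesimal lifting, as in 4.1(1). On the formal neighborhood of $\bigcup\Delta_w^\sharp$, choose a generator and a trivialization of $E$. A point of $M_{\mathcal Y}$ is given there by an arbitrary section $X$ of $\mathfrak g$. This section determines the cover and the pairs $(\Delta_w,\alpha_w)$. It lifts with any prescribed jet. If it is everywhere regular, it also lifts with any prescribed invariant, since $\chi$ is smooth on the regular locus.

On the affine complement, a cover with a Higgs structure is the same as an $N_G(T)$-torsor. This torsor lifts, and so do the gluing isomorphisms, because $N_G(T)$ is smooth. This proves the first two assertions.

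For $D_1$ large, choose a section $\theta$ of $\mathcal V(D_1)$ on $C\times B$ which is generically a generator above $b$. After shrinking $B$, it defines a morphism $B\to A_{D_1}^{ani}$. It is a generator outside a relative Cartier divisor. A Higgs field $\phi$ with invariant $\chi(\theta)$ determines $\mu$ outside this divisor, by the rule $\mu(\theta)=\phi$. The extension of $\mu$ across the divisor is a closed condition. When $\mu$ extends, the required identities hold by density. So $M_B$ is closed in $M_{D_1}\times_{A_{D_1}}B$, and (1) applies. $\square$

For $w\in S$, let $\mathcal F_w^\circ$ be an integral unitary complex, with $\mathcal F_v^\circ=\mathcal E$. Put
$$K_B=\mathsf h_*\mathrm{ev}^*(\boxtimes\mathcal F_w^\circ),\qquad d=r(g-1)+N\deg D.$$
Let us show:
$$(2)\qquad [K_B]=\mathbf L^d\,\mathcal L\,\prod_{w\in S}R_{\mathcal F^\circ_w}.$$

We compare traces at a point of $B_0(k')$; both sides vanish elsewhere. Choose a generator at the generic point of $C$, with invariant $a'$. By Weil's uniformization, the trace of $K_B$ is an integral of the form 1.5(3) over $\mathfrak g_{a'}$. The hypothesis at $v$ holds by 1.6.

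By the product formula, we may use the local measures $|\mathrm{disc}(a')|^{-1/2}\omega_{a'}$. By 1.5(1), these do not depend on the generator. At a point $x$ outside $\bigcup\Delta_w^\sharp$, we integrate over the integral points of a smooth form of $G/T$. This gives $L_x(1,\sigma)$. The points of $\Delta_w^\sharp$ give $|k'|^{\deg\Delta_w/2}\rho_{f_w}(\tilde\alpha_w)$. Finally, $\sum_w\deg\Delta_w=2N\deg D$. This proves (2).

### 4.5 The Hitchin fibration

An *Eisenstein family* is a family $\mathcal F=(\mathcal F_w)$ of unitary complexes, with $\mathcal F_w=\mathbf 1$ for almost all $w$ and $\mathcal F_v=\mathbf m(\lambda_v)\mathcal E$ at a chosen place $v$. Choose divisors $D'\le D$ whose lattices $L'_w\subset L_w$ define the $\mathcal F_w$. We call the family *ample* if one can take $\deg D'\ge2g$.

Restriction of $(E,\phi)$ to $D-D'$ gives a morphism $\mathrm{ev}$ from $M_D$ to the product of the quotient stacks of the $L_w/L_w'$. Put
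$$K(\mathcal F)=\mathsf h_!\,\mathrm{ev}^*(\boxtimes\mathcal F_w).$$
This complex does not change when $D$ is enlarged. It is supported on a closed subset of $A_D$ contained in $A_D^{ani}$.

**Proposition.** *If $\mathcal F$ is an ample Eisenstein family, then $K(\mathcal F)$ is balanced and*
$$t^s_{K(\mathcal F)}(a)=q^{r(g-1)s}\prod_w\rho^s_{\mathcal F_w}(a).$$

We prove Proposition 3.1(ii) at the same time.

Proof. The obstruction to the smoothness of $\mathrm{ev}$ at $(E,\phi)$ is dual to the space of sections of $\mathrm{ad}E\otimes\Omega_C(-D')$ which commute with $\phi$. Above $A_D^{ani}$, such a section is generically semisimple. Its invariants are sections of line bundles of negative degree, so it is also nilpotent. Hence it is zero.

So $\mathrm{ev}$ is smooth there, and $\dim M_D=\dim\mathfrak g\cdot\deg D$ by Riemann–Roch. The definition of unitarity now shows that $\mathrm{ev}^*(\boxtimes\mathcal F_w)$ is perverse and pure of weight $0$. By Lemma 1.3(i), $K(\mathcal F)$ is balanced.

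The same argument shows that evaluation of $\phi$ at any one point of $C$ is smooth. The non-regular elements have codimension $3$ in $\mathfrak g$. So the everywhere regular Higgs fields are dense above $A_D^{ani}$.

Write $\mathcal F_w=\mathbf m(\lambda_w)\mathcal F_w^\circ$ with $\mathcal F^\circ_w$ integral, and use the notation of 4.1 and 4.4. We have
$$\dim A_D=(N+r)\deg D+r(1-g),\qquad\dim M_D=\dim A_D+d.$$
The scheme $A'=A^\circ\times_{\mathcal Y}B$ is smooth over $A_D$. It has a rational point above $a$ and $b$. Let $i:A'\to B$ be the projection.

Each component of $M_B\times_BA'$ contains an everywhere regular point. At such a point $M_B\to B$ is smooth, necessarily of relative dimension $d$. So, after shrinking $B$, the stack $M_B$ is smooth of dimension $\dim B+d$. Therefore $K_B\langle\dim B+d\rangle$ is balanced.

Its image under $i^*\langle\dim A'-\dim B\rangle$ is the normalized smooth pullback of $K(\mathcal F)$, which is balanced too. Lemma 1.3(ii) gives
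$$t^s_{K(\mathcal F)}(a)=(qz^2)^{-\dim M_D/2}\,z^{\dim A_D-\dim B}\,t^s_{K_B}(b).$$
Now apply 4.4(2) and Lemma 4.2. The scalar factor is $q^{(d-\dim A_D)/2}z^d$, and we obtain
$$(1)\qquad t^s_{K(\mathcal F)}(a)=q^{r(g-1)s}\prod_w|\lambda_w|_w^\kappa\ \rho^s_{\mathcal F_w^\circ}(\lambda_w\cdot a).$$

The left side does not depend on the choice of $\lambda_w$ at a place $w\ne v$. Fix such a place, and take $\mathbf 1$ at all places other than $v$ and $w$. As $|\lambda_v|_v$ tends to $0$, the family becomes ample. By Riemann–Roch, we can then find $a$ in $\lambda_v^{-1}\cdot\mathfrak E$ which is integral outside $\{v,w\}$ and approximates any given element at $w$. The factors in (1) away from $w$ are non-zero, as one sees at $s=1$. Hence the factor at $w$ does not depend on $\lambda_w$.

This proves Proposition 3.1(ii) for unitary complexes, and so for all complexes by linearity. With it, (1) is the required formula. $\square$

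## 5. A reciprocity law

Let $\mathcal F$ be an Eisenstein family. Let $S=S_1\sqcup S_2$ be a finite set of places with $v\in S_1$. We assume that, outside $S$, $\mathcal F_w=\mathbf 1$ and $\eta$ has neither zero nor pole. Let $\varphi$ be a locally constant function on $\prod_{w\in S_1}\mathfrak c(F_w)$. For $c\in\mathbf F^\times$, define elements of $\mathcal S(\mathbb A)$ by
$$f(a)=\varphi(a)\prod_w\rho^s_{\mathcal F_w}(a),\qquad f^c(a)=\varphi\big((-1/c)\cdot a\big)\prod_w\rho^s_{\mathfrak F\mathbf n(c)\mathcal F_w}(a).$$
Let $\Sigma$ be the finite set of $a\in A_D(k)$ such that $\lambda_v\cdot a\in\mathfrak E$ at $v$.

**Proposition.** *Suppose either that $\mathcal F$ is ample, or that $\varphi$ vanishes on $\Sigma$. If $|c|_w$ is large enough for $w\in S_1$ and small enough for $w\in S_2$, then $\Lambda(f)=\Lambda(f^c)$.*

Proof. For $w\in S_1$, let $J_w$ be the quotient of the lattice $\lambda_w^{-1}\cdot\mathfrak c(\mathfrak o_w)$ by a small sublattice, and put $J=\prod J_w$. We choose the sublattices so that $\varphi$ factors through $J(k)$ and the linear map $\iota:A_D\to J$ is injective.

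Shrink the $L'_w$ so that $\chi$ defines morphisms $L_w/L'_w\to J_w$. Push $\boxtimes\mathcal F_w$ forward along their graph. This gives a family $\mathcal G$ of test complexes parametrized by $J$. For any such family, let $\Theta$ denote the result of pulling back to $M_D\times J$, with $D$ large, and taking the direct image with compact supports to $J$. Then
$$\Theta(\mathcal G)=\iota_*K(\mathcal F).$$
The residue theorem gives $\Theta(\mathbf n(c)\mathcal G)=\Theta(\mathcal G)$.

Put $\mathcal F'_w=\mathfrak F\mathbf n(c)\mathcal F_w$. By Lemma 1.7:

- $\mathcal F'_w=\gamma(c)\otimes\mathbf n(-1/c)\mathbf m(-1/c)\mathcal F_w$ if $w\in S_1$, or if $w\notin S$ and $|c|_w>1$;
- $\mathcal F'_w=\mathfrak F\mathcal F_w$ if $w\in S_2$;
- $\mathcal F'_w=\mathbf 1$ at all other places.

If we omit the factors $\gamma(c)$ and $\mathbf n(-1/c)$, we obtain an Eisenstein family. It is ample, since its invariance lattices at $S_1$ grow with $c$. The omitted factors only twist its complex by a lisse sheaf of rank one and weight $0$ on the Hitchin base. So Proposition 4.5 holds for $\mathcal F'$, by 2.3(1). Let $A_c$ be the Hitchin base of $\mathcal F'$.

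Now apply Lemma 1.7 to the family $\mathcal G$. It shows that $\mathfrak F\mathbf n(c)\mathcal G$ is the direct image of $\boxtimes\mathcal F'_w$ along the graph of $Y\mapsto\chi(-Y/c)$. Hence
$$\Theta(\mathfrak F\mathbf n(c)\mathcal G)=\pi_!K(\mathcal F'),$$
where $\pi:A_c\to J$ is the linear map $a\mapsto(-1/c)\cdot a$.

Let us show:

(1) $\Theta(\mathfrak F\mathcal H)\simeq\Theta(\mathcal H)$ for $\mathcal H=\mathbf n(c)\mathcal G$.

Both families have Eisenstein support at $v$. By 4.4(1), their pullbacks are supported above one open substack $\mathcal U$ of finite type in $\mathrm{Bun}_G$. Choose $D_2\le D_1$ defining $\mathcal H$, and such that
$$H^1(\mathrm{ad}E(D_1))=0=H^0(\mathrm{ad}E(D_2))\quad\text{for all }E\in\mathcal U.$$
The spaces $H^0(\mathrm{ad}E(D_1)/\mathrm{ad}E(D_2))$ form a vector bundle on $\mathcal U$, and $H^0(\mathrm{ad}E(D_1))$ is a subbundle. By Serre duality, its annihilator is $H^0(\mathrm{ad}E\otimes\Omega_C(-D_2))$.

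The direct image of a complex restricted to a subbundle is isomorphic, up to shift and twist, to the direct image of its Fourier transform restricted to the annihilator [La, 1.2]. With our self-dual normalizations, the shift and twist vanish by Riemann–Roch. Taking the direct image from $\mathcal U\times J$ to $J$ gives (1).

We have thus obtained an isomorphism
$$(2)\qquad\pi_!K(\mathcal F')\simeq\iota_*K(\mathcal F).$$

Suppose that $\mathcal F$ is ample. Then $K(\mathcal F')$ and $\iota_*K(\mathcal F)$ are both balanced, and $\pi$ is affine. Lemma 1.3(ii) gives
$$\pi_!\,t^s_{K(\mathcal F')}=\iota_*\,t^s_{K(\mathcal F)}.$$
Multiply by $\varphi$, sum over $J(k)$, and apply Proposition 4.5 on both sides. This gives $\Lambda(f^c)=\Lambda(f)$.

Suppose instead that $\varphi$ vanishes on $\Sigma$. Then $\Lambda(f)=0$. By (2), the stalks of $\pi_!K(\mathcal F')$ vanish at the points of $J(k)$ outside $\iota(\Sigma)$. Over $\bar k$, each $\pi_!\,{}^pH^jK(\mathcal F')[-j]$ is a direct summand of this complex. So $\pi_!\,t^s_{K(\mathcal F')}$ vanishes outside $\iota(\Sigma)$, and $\Lambda(f^c)=0$. $\square$

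## 6. End of the proofs

### 6.1 Proof of Theorem 3.1

Changing $\psi_F$ composes $\mathfrak F$ with a dilation. So we may take $\mathbf F=k(t)$, $\eta=dt$ and $F=F_w$ for a finite place $w$. Let $\mathcal F_1,\dots,\mathcal F_m$ be unitary test complexes, and let $e_1,\dots,e_m\in\mathbb C(z)$. Let us show:

(1) if $\sum e_i\rho^s_{\mathfrak F\mathcal F_i}=0$, then $\sum e_i\rho^s_{\mathcal F_i}=0$.

Fix $a_0\in\mathfrak c^{rs}(F)$. Take $v=\infty$, $S_1=\{v\}$ and $S_2=\{w\}$. Complete each $\mathcal F_i$ to an Eisenstein family, with $\mathbf m(\lambda)\mathcal E$ at $v$ and $\mathbf 1$ at the other places.

For $|\lambda|_v$ small, these families are ample. There is then an $a\in\mathfrak c(\mathbf F)$ which is integral outside $\{v,w\}$, satisfies $\lambda\cdot a\in\mathfrak E$ at $v$, and is so close to $a_0$ at $w$ that the $\rho^s_{\mathcal F_i}$ take the same values at $a$ and $a_0$. Choose $\varphi$ equal to $1$ at $a$ and to $0$ at the other points of $A_D(k)$.

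For suitable $c$, the proposition of Section 5 reads
$$(2)\qquad \beta\,\rho^s_{\mathcal F_i}(a_0)=\sum_{a'}\beta_{a'}\,\rho^s_{\mathfrak F\mathcal F_i}(a').$$
The sum is finite. The coefficients $\beta$ and $\beta_{a'}$ are products over the places other than $w$, so they do not depend on $i$. Moreover $\beta\ne0$, as one sees at $s=1$. This proves (1).

Apply (1) to the complexes $\mathfrak F\mathcal F_i$, and use $\mathfrak F^2=\mathbf m(-1)$. This gives the converse implication. So $\mathfrak F_s$ is well defined and bijective. It fixes $\rho^s_{\mathbf 1}$ whenever $\mathfrak F\mathbf 1=\mathbf 1$.

Finally, consider a word in the generators which acts trivially on $C_c^\infty(\mathfrak g(F))$. Its image in $SL_2(F)$ is trivial. So it multiplies the trace functions over $k'$ by a scalar $\gamma_{k'}$, with $\gamma_k=1$. Apply the word to $\mathbf 1$ and take the stalk at $0$. This gives a class $\gamma$ on $\mathrm{Spec}\,k$ with traces $\gamma_{k'}$, and the word multiplies the class of every test complex by $\gamma$. The word preserves unitarity, so $\gamma$ has weight $0$. Hence $t^s_\gamma=\gamma_k=1$, and the word acts trivially on $\mathcal S(F)$. $\square$

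### 6.2 Proof of Theorem 3.2

By Lemma 1.7, every element $u$ of $\mathcal S(F_w)$ satisfies $\mathfrak F_s\mathbf n(c)u=\gamma(c)\,\mathbf n(-1/c)\mathbf m(-1/c)u$ for $|c|_w$ large. So the function $f^c$ of Section 5 equals $\mathfrak F_s\mathbf n(c)f$.

Let $f$ be as in the theorem. Let us show:

(1) for almost every place $x$, the following holds. Let $S=S_1\sqcup S_2$ be large enough, with $v,x\in S_1$. If $|c|_w$ is large enough on $S_1$ and small enough on $S_2$, then $\Lambda(f)=\Lambda(\mathfrak F_s\mathbf n(c)f)$.

The function $\rho^s_{\mathcal E}$ is non-zero at every point of $\mathfrak E$. So by linearity we may assume that $f=\varphi_v\prod\rho^s_{\mathcal F_w}$, where $\mathcal F$ is an Eisenstein family and $\varphi_v$ is locally constant. Choose $x$ so that $\mathcal F_x=\mathbf 1$ and every element of $\Sigma$ is integral at $x$ with unit discriminant. Let $\varphi_x$ be the characteristic function of the set of such elements in $\mathfrak c(F_x)$.

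The second case of the proposition of Section 5 applies to $(1-\varphi_x)f$. The function $\varphi_x\rho^s_{\mathbf 1}$ has compact regular support. So, for $|\lambda|_x$ as small as we like, it is the product of $\rho^s_{\mathbf m(\lambda)\mathbf 1}$ and a locally constant function. The family obtained by putting $\mathbf m(\lambda)\mathbf 1$ at $x$ is ample. Hence the first case applies to $\varphi_xf$. This proves (1).

Assertion (1) also holds for $\mathfrak F_sf$, with $v'$ and another auxiliary place $x'$. Choose $S$ with $v,x\in S_1$ and $v',x'\in S_2$. By weak approximation, choose $c$ large on $S_1$ and small on $S_2$. Then $-1/c$ is large on $S_2$ and small on $S_1$. We obtain
$$\Lambda(f)=\Lambda\big(\mathfrak F_s\mathbf n(c)f\big),\qquad\Lambda(\mathfrak F_sf)=\Lambda\big(\mathfrak F_s\mathbf n(-1/c)\mathfrak F_sf\big).$$
In the Weil representation we have the relation
$$\mathfrak F\,\mathbf n(c)=\gamma(c)\,\mathbf n(-1/c)\,\mathbf m(1/c)\,\mathfrak F\,\mathbf n(-1/c)\,\mathfrak F.$$
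By Theorem 3.1, it holds on each $\mathcal S(F_w)$. The product of the Weil indices over all places is $1$ [We]. So 3.2(1) shows that the two right sides above are equal. $\square$

### 6.3 Three consequences

*Sums of $L$-functions.* Take $\mathbf F=k(t)$ and $\eta=dt$. For a regular element $a\in\mathfrak c(k[t])$, put
$$\mathsf L(s,a)=\prod_{w\ne\infty}\rho^s_{\mathbf 1}(a).$$
If $\mathrm{disc}(a)$ is squarefree, this is the finite part of the Artin $L$-function $L(s,\sigma_a)$. Let $\varphi$ be a locally constant function supported in $t^e\cdot\mathfrak E\subset\mathfrak c(F_\infty)$, with $e\ge2$. Apply Section 5 with $S_1=\{\infty\}$ and $S_2=\emptyset$. For every polynomial $c$ of large enough degree,
$$\sum_a\varphi(a)\,\mathsf L(s,a)=\gamma(c)\,|c|_\infty^{-r/2-N(1-s)}\sum_a\psi_\infty\!\big(-Q(a)/c\big)\,\varphi\big((-1/c)\cdot a\big)\,\mathsf L(s,a).$$
Both sums run over the regular elements of $\mathfrak c(k[t])$. If $\varphi$ has small support, the left side is a single $L$-function. So this twisted first moment, over a family of arbitrarily large conductor, has an exact value.

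*Non-standard endoscopy.* Let $G'$ be the simply connected group of the dual type. Identify the Cartan subalgebras, the Weyl groups and the quadratic forms of $G$ and $G'$. Then the two transforms $\mathfrak F_s$ agree on the intersection of the two spaces $\mathcal S(F)$. This intersection contains $C_c^\infty(\mathfrak c^{rs}(F))$ and $\rho^s_{\mathbf 1}$.

Indeed, the non-standard fundamental lemma [N2], applied over all $k'$, identifies the classes $R_{\mathbf 1}$. It therefore identifies the functions $\rho^s_{\mathbf 1}$, and likewise the functions $\rho^s_{\mathcal E}$. The Weil indices agree, because the orthogonal complement of $\mathfrak t$ in $\mathfrak g$ is hyperbolic. So the coefficients in 6.1(2) are the same for $G$ and $G'$, and that formula determines $\mathfrak F_s^{-1}$.

*The spaces $FC$.* Suppose that $p$ is large and that $\psi_F$ has conductor $\varpi\mathfrak o$. Let $FC_s^{st}$ be the space of $f\in\mathcal S(F)$ such that $f$ and $\mathfrak F_sf$ are both supported on topologically nilpotent elements.

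Take a cuspidal character sheaf with nilpotent support on the reductive quotient of a parahoric subalgebra, as in [W2]. Its Fourier transform also has nilpotent support [Lu]. Averaging it over $G(\mathfrak o)$ gives a test complex $\mathcal F$ with $\rho^s_{\mathcal F}\in FC_s^{st}$. By Proposition 3.1(i), the stable orbital integral of every element of $FC(\mathfrak g(F))$ is the value at $s=1$ of an element of $FC_s^{st}$.
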